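# Continuity of the density of states for analytic potentials in dimension five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the integrated density of states of a Schrödinger operator on $\mathbb R^5$ is continuous for every stationary potential with a bounded holomorphic extension to a strip. No independence, mixing or arithmetic condition is imposed, and the modulus of continuity is uniform over the class. In dimension four, the same argument gives log-Hölder continuity.

## 1 Introduction

Let $V$ be a bounded real random field on $\mathbb R^d$ which is stationary, in the sense that its law is invariant under translations by $\mathbb Z^d$. The density of states of $H=-\Delta+V$ is the measure
$$
\nu(I):=\mathbb E\operatorname{tr}\big(\mathbf 1_{[0,1)^d}\,\mathbf 1_I(H)\,\mathbf 1_{[0,1)^d}\big).
$$
It counts the states per unit volume with energy in $I$. Its distribution function is the integrated density of states.

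Simon (2000, Problem 14) asked for a proof that this function is continuous. Bourgain and Klein (2013) gave one for $d\le3$. We consider $d=4$ and $d=5$ for analytic potentials. For $a,M>0$, let $\mathcal A(a,M)$ be the set of functions that are holomorphic and bounded by $M$ on $\{z\in\mathbb C^d:|\operatorname{Im}z|<a\}$, and real on $\mathbb R^d$. We prove the following.

1. In dimension five, $\nu$ has no atoms for any stationary potential with values in $\mathcal A(a,M)$. In dimension four, its distribution function is log-Hölder continuous.
2. Let $d\ge4$ and let $V$ be periodic and analytic. At a suitable complex quasimomentum of size $\tau$, the operator has on average $O(\tau^{d-5})$ singular values below $e^{-3\tau}$ per unit volume, uniformly in the period. Treating $V$ as a bounded perturbation gives only $O(\tau^{d-4})$.

The first statement answers Simon's question for analytic potentials in these dimensions. We do not settle it for merely bounded potentials, nor for $d\ge6$. The published continuity results in dimensions $d\ge4$ that we know of require structural assumptions on the potential, such as periodicity or independent couplings. Section 6 discusses these results and the origins of the techniques we use.

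**Notation.** Write $D=-i\nabla$ and $\langle t\rangle=(1+|t|^2)^{1/2}$. A number is dyadic if it lies in $2^{\mathbb Z}$. The symbol $\operatorname{avg}$ denotes a normalised integral, taken over a period cell unless stated otherwise. For a holomorphic function $F$ and $y\in\mathbb R^d$, put $F^{[y]}:=F(\cdot+iy)$. Let $\mathcal S:=\{|\operatorname{Im}z|\le d\}$. Fix a smooth $\varphi:[0,\infty)\to[0,1]$ equal to one on $[0,1]$ and to zero on $[2,\infty)$. For dyadic $\alpha$, set
$$
S_\alpha:=\varphi(|D|/\alpha),\qquad V_\alpha:=(S_\alpha-S_{\alpha/2})V .
$$
Unmarked norms of functions are $L^2$ norms. The constant $C$ may differ between occurrences.

## 2 Main results

**Theorem 1.** *Let $V$ be stationary, with $V\in\mathcal A(a,M)$ almost surely, and let $E_0>0$. There is a constant $C=C(a,M,E_0)$ such that, for $|E|\le E_0$ and $0<\varepsilon\le e^{-e}$,*
$$
\nu([E-\varepsilon,E+\varepsilon])\le
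\begin{cases}
C\,\big(\log\log(1/\varepsilon)\big)^{-1/2}, & d=5,\\[2pt]
C\,\big(\log(1/\varepsilon)\big)^{-1/6}, & d=4.
\end{cases}
$$

We deduce the theorem from estimates for periodic potentials that do not depend on the period. Call a real potential *normalised*, with constant $B$, if it is $L\mathbb Z^d$-periodic for some $L\ge1$, is holomorphic near $\mathcal S$, and satisfies
$$
\sup_{\mathcal S}|V|\le B,\qquad \|V_\alpha\|_{L^\infty(\mathbb R^d)}\le Be^{-5d\alpha}\quad\text{for all dyadic }\alpha. \tag{1}
$$
Constants in statements about normalised potentials depend only on $d$ and $B$, and on any parameter shown as a subscript.

Let $\mathbb T:=\mathbb R^d/L\mathbb Z^d$ and $\mathcal B:=[0,2\pi/L)^d$. For $\zeta\in\mathbb C^d$, let $H(\zeta):=(D+\zeta)^2+V$ on $H^2(\mathbb T)$. For real $k$, let $n(k)$ be the number of eigenvalues of $H(k)$ in $[-\varepsilon,\varepsilon]$. By Floquet theory (Reed and Simon, 1978, Section XIII.16), the density of states of the periodic operator satisfies
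$$
\nu([-\varepsilon,\varepsilon])=L^{-d}\operatorname{avg}_{k\in\mathcal B}n(k). \tag{2}
$$

For dyadic $\tau\ge2$, put $\mu_\alpha:=\operatorname{avg}|V_\alpha|^2$ and
$$
\delta(\tau):=\frac1{\log\tau}+\sum_{\alpha}\min\big\{\tau^2\alpha,(\tau^2\alpha)^{-1/20}\big\}\,\mu_\alpha^{1/2}.
$$
The sum measures the part of $V$ that varies on the length scale $\tau^2$. Since $\sum_\alpha\mu_\alpha\le C$, Young's inequality for sequences gives
$$
\sum_{\tau\ge2\ \mathrm{dyadic}}\delta(\tau)^2\le C. \tag{3}
$$

**Theorem 2.** *Let $d\ge4$ and let $V$ be normalised. For every dyadic $\tau\ge\tau_0(d,B)$ there are a unit vector $\mathbf e$ and a measurable function $m:\mathcal B\to\{0,1,2,\dots\}$ with*
$$
\operatorname{avg}_{\mathcal B}m\le CL^d\tau^{d-5}\delta(\tau)
$$
*such that, for every $k\in\mathcal B$, the inequality*
$$
\|u\|\le e^{3\tau}\,\|H(k+i\tau\mathbf e)u\| \tag{4}
$$
*holds on a subspace of $H^2(\mathbb T)$ of codimension at most $m(k)$.*

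Subharmonicity transfers this estimate to real quasimomenta.

**Lemma 3.** *In the setting of Theorem 2, with $\tau_0$ large enough, every $0<\varepsilon<1$ satisfies*
$$
\nu([-\varepsilon,\varepsilon])\le L^{-d}\operatorname{avg}_{\mathcal B}m+\frac{C\tau^{d+1}}{\log(1/\varepsilon)} .
$$

*Proof.* Fix $k\in\mathcal B$ and abbreviate $H=H(k+z\mathbf e)$, where $z\in\mathbb C$ and $|z|\le2\tau$. Let $P$ project onto the frequencies $|\eta|\le10\tau$, and put $Q:=I-P$. The rank $n_0$ of $P$ is at most $C(\tau L)^d$.

For $|\eta|>10\tau$ we have $|(\eta+k+z\mathbf e)^2|\ge|\eta|^2/4$. Thus $QHQ$ has an inverse on the range of $Q$ of norm $O(\tau^{-2})$. The Schur complement
$$
X(z):=PHP-PV(QHQ)^{-1}QVP
$$
is holomorphic near the disc, and $\|X(z)\|\le C_1\tau^2$ for some $C_1\ge4$.

For $v$ in the range of $P$, the function $u=v-(QHQ)^{-1}QVv$ satisfies $Hu=Xv$ and $\|u\|\ge\|v\|$. By (4), at most $m(k)$ singular values of $X(i\tau)$ are smaller than $e^{-3\tau}$.

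In the other direction, every $u\in H^2(\mathbb T)$ satisfies
$$
XPu=PHu-PV(QHQ)^{-1}QHu,\qquad Qu=(QHQ)^{-1}(QHu-QVPu).
$$
If $\|Hu\|\le\varepsilon\|u\|$, these identities give $\|Qu\|\le\|u\|/2$ and $\|XPu\|\le4\varepsilon\|Pu\|$. Hence, for real $t$, at least $n(k+t\mathbf e)$ singular values of $X(t)$ are at most $4\varepsilon$. In particular $n(k+t\mathbf e)\le n_0$.

Suppose that $m(k)<n_0$. Let $\Phi(z)$ be the logarithm of the product of the $n_0-m(k)$ largest singular values of $X(z)/(C_1\tau^2)$. This product is the norm of an exterior power, so $\Phi$ is subharmonic. Moreover,
$$
\Phi\le0,\qquad \Phi(i\tau)\ge-Cn_0\tau,\qquad \Phi(t)\le-\big(n(k+t\mathbf e)-m(k)\big)\log(1/\varepsilon)\quad(t\text{ real}).
$$
Let $\varpi$ be harmonic measure at $i\tau$ in the upper half-disc of radius $2\tau$, restricted to the diameter. Its mass is a positive absolute constant. Subharmonicity gives
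$$
\int\big(n(k+t\mathbf e)-m(k)\big)\,\varpi(dt)\le\frac{Cn_0\tau}{\log(1/\varepsilon)} .
$$
This also holds when $m(k)\ge n_0$, as the integrand is then nonpositive. Average over $k$, use the periodicity of $n$ under the dual lattice, and apply (2). ∎

The next reduction follows by periodising and dilating the potential; see Appendix A.1.

**Lemma 4.** *It suffices to prove the bounds of Theorem 1 at $E=0$ for normalised potentials and $\varepsilon\le\varepsilon_0$, with $C$ and $\varepsilon_0$ depending only on $B$.*

*Proof of Theorem 1.* Let $V$ be normalised and put $\ell:=\log(1/\varepsilon)$. Theorem 2 and Lemma 3 give, for every dyadic $\tau\ge\tau_0$,
$$
\nu([-\varepsilon,\varepsilon])\le C\tau^{d-5}\delta(\tau)+C\tau^{d+1}/\ell .
$$
For $d=4$, take $\tau$ comparable to $\ell^{1/6}$. For $d=5$, the interval $[\ell^{1/14},\ell^{1/7}]$ contains at least $C^{-1}\log\ell$ dyadic numbers. By (3), one of them has $\delta(\tau)\le C(\log\ell)^{-1/2}$. For this choice the second term is at most $C\ell^{-1/7}$. ∎

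**Remark (Examples).** Theorem 1 applies to $\sum_{n\in\mathbb Z^d}q_n\exp(-|x-n-\sigma_n|^2)$ for any bounded stationary family of couplings $q_n$ and displacements $\sigma_n$. It also applies to the convolution of any bounded stationary field with a Gaussian, and to any such field with bounded Fourier support. Correlations may decay arbitrarily slowly, or not at all.

It remains to prove Theorem 2. Section 3 constructs weights that remove most of the potential. Section 4 combines the weights belonging to different frequencies, and Section 5 counts the remaining exceptional vectors.

## 3 Transport weights from averaging over planes

From now on $d\ge4$, the potential is normalised, and $\tau$ is dyadic and large. For a unit vector $\mathbf e$, put
$$
p(\eta):=(\eta+i\tau\mathbf e)^2,\qquad \Sigma:=\{\tau\omega:\ |\omega|=1,\ \omega\perp\mathbf e\}.
$$
Write $\eta=\eta_1\mathbf e+\eta'$ with $\eta'\perp\mathbf e$. The factorisation $p=(\eta_1+i\tau-i|\eta'|)(\eta_1+i\tau+i|\eta'|)$ gives
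$$
|p(\eta)|\ge(\tau^2+|\eta|^2)^{1/2}\operatorname{dist}(\eta,\Sigma). \tag{5}
$$
Around a point $\tau\omega$ of $\Sigma$,
$$
p(\tau\omega+\eta)=Z(\eta)+|\eta|^2,\qquad Z(\eta):=2\tau(\omega+i\mathbf e)\cdot\eta .
$$
Thus $Z(D)$ is a Cauchy–Riemann operator in the plane spanned by $\mathbf e$ and $\omega$. The subscripts $\parallel$ and $\perp$ denote components in this plane and orthogonal to it.

For $\lambda\le1$, the set $\{|p|\le\lambda\}$ has volume of order $\tau^{d-4}\lambda^2$. We therefore aim to reduce the potential to the effective size
$$
\lambda:=\big(\delta(\tau)/\tau\big)^{1/2},\qquad\text{so that}\quad (\tau\log\tau)^{-1/2}\le\lambda\le C\tau^{-1/2}.
$$
For a periodic function $F$ depending on the orthonormal pair $(\mathbf e,\omega)$, write
$$
[F]_q:=\big(\operatorname{avg}_{\mathbf e,\omega}\operatorname{avg}_x|F|^q\big)^{1/q},
$$
where the pair has the rotation-invariant law.

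**Proposition 5.** *For each orthonormal pair $(\mathbf e,\omega)$ there are periodic functions $\psi=\psi^\omega$, $r$ and $f$, holomorphic near $\mathcal S$, with*
$$
V=Z(D)\psi+r+f,
$$
*and a smooth periodic function $G$ on $\mathbb R^d$ with $\lambda\le G\le1$. They depend measurably on the pair and have the following properties.*

1. *On $\mathcal S$, and for fixed $\mathbf e$,*
$$
|\psi^\omega|\le\frac{\tau}{100},\qquad|\psi^\omega-\psi^{\omega'}|\le\frac{\tau}{100}|\omega-\omega'|,\qquad|\nabla\psi|+|\Delta\psi|\le1 .
$$
2. *On $\mathcal S$ we have $|f|\le C\log\tau$. For $|y|\le d$,*
$$
\big[\,|f^{[y]}|+|\nabla\psi^{[y]}|+|\Delta\psi^{[y]}|\,\big]_2\le C\tau^{-0.51}\log\tau .
$$
3. *On $\mathbb R^d$, the function $r$ is real and $|r|\le C\log^2\tau$. Its Fourier support lies in $\{|\eta|\le C\tau^{-0.95}\}$.*
4. *We have $[G]_{5/2}\le C\lambda$. On $\mathbb R^d$, for every $n\ge1$,*
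$$
\tau\big(|\nabla_\parallel r|+|\nabla_\parallel G|\big)\le CG^2,\qquad|\nabla^nr|+|\nabla^nG|\le C_n\tau^{-0.6}G .
$$

*Proof sketch.* Decompose $V$ according to the size $\alpha$ of the frequency and the size $s\alpha$ of its component in the plane. A random plane makes this component so small with probability $O(s^2)$. Pieces with very small $s$ are therefore small in mean square, and they form $f$.

On the other pieces we would like to invert $Z(D)$, but the result may vary too quickly with $\omega$. We cut each piece at the largest height compatible with property 1 and invert $Z(D)$ on the lower part. The upper parts are rare and vary slowly along the plane. Together with the lowest frequencies of $V$, they form $r$. The function $G^2$ is a smooth majorant of $\lambda^2+\tau|\nabla_\parallel r|$, up to a constant. Appendix A.2 contains the complete proof. ∎

## 4 Frequency localisation from analyticity

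The weights $e^{\psi^\omega}$ can be exponentially large in $\tau$, and each is useful only near the frequency $\tau\omega$. We now show that they can be used simultaneously.

Fix $\mathbf e$ and $k$. We work with $k$-quasiperiodic functions, so that $H(k+i\tau\mathbf e)$ becomes $\mathcal H:=p(D)+V$. Fix also a lattice $\Xi:=\xi_0+\mathbb Z^d$. For $\xi\in\mathbb R^d$, put
$$
\omega(\xi):=\xi'/|\xi'|,\qquad\psi_\xi:=\min\{1,2|\xi'|/\tau\}\,\psi^{\omega(\xi)},
$$
with $\psi_\xi=0$ if $\xi'=0$. Since $|\omega(\xi)-\omega(\zeta)|\le2|\xi-\zeta|/|\xi'|$, property 1 gives
$$
|\psi_\xi-\psi_\zeta|\le|\xi-\zeta|/4\qquad\text{on }\mathcal S. \tag{6}
$$

Let $J_\xi$ be the Fourier multiplier with symbol $J_\xi(\eta)=\prod_{j=1}^d\operatorname{sech}(\eta_j-\xi_j)$, in standard coordinates. For $y\in\{-1,1\}^d$, put
$$
\theta_y(\eta):=2^{-d}e^{y\cdot(\eta-\xi)}J_\xi(\eta).
$$
These symbols are nonnegative and sum to one. All sums over $y$ below run over $\{-1,1\}^d$.

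**Lemma 6.** *If $F$ is periodic and holomorphic near $\mathcal S$, then*
$$
J_\xi F=\sum_y\theta_y(D)\,F^{[y]}J_\xi . \tag{7}
$$
*In particular, $\|J_\xi Fu\|\le2^d\sup_{\mathcal S}|F|\,\|J_\xi u\|$.*

*Proof.* The matrix element of the right-hand side from frequency $\tilde\eta$ to frequency $\eta$ is
$$
\sum_y2^{-d}e^{y\cdot(\eta-\xi)}J_\xi(\eta)\,\hat F(\eta-\tilde\eta)\,e^{-y\cdot(\eta-\tilde\eta)}J_\xi(\tilde\eta)
=J_\xi(\eta)\hat F(\eta-\tilde\eta)\sum_y\theta_y(\tilde\eta).
$$
The last sum is one, which leaves the matrix element of $J_\xi F$. ∎

For a $k$-quasiperiodic $u\in H^2_{\rm loc}$, define
$$
w_\xi:=J_\xi e^{\psi_\xi}u,\qquad w_\xi^\sharp:=e^{|D-\xi|/2}w_\xi,\qquad h_\xi:=J_\xi e^{\psi_\xi}\mathcal Hu .
$$
The next lemma says that $w_\xi$ is concentrated near the frequency $\xi$, on average over $\xi$.

**Lemma 7.** *With all sums taken over $\xi\in\Xi$,*
$$
\sum\|w_\xi^\sharp\|^2\le C\sum\|w_\xi\|^2<\infty, \tag{8}
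$$
$$
\|u\|^2\le Ce^{2\tau}\sum\|w_\xi\|^2,\qquad\sum\|h_\xi\|^2\le Ce^{2\tau}\|\mathcal Hu\|^2 . \tag{9}
$$

*Proof.* The function $\sum_\xi J_\xi(\eta)^2$ is bounded above and below by positive constants. Lemma 6 with $F=e^{\pm\psi_\xi}$ therefore gives (9) and the finiteness in (8).

Let $\zeta\in\Xi$ and $Q_\zeta:=\zeta+[0,1)^d$. On $Q_\zeta$ we have $J_\zeta\ge1/C$ and $J_\xi\le Ce^{-|\xi-\zeta|}$. Apply Lemma 6 at $\zeta$ with $F=e^{\psi_\xi-\psi_\zeta}$. By (6),
$$
\|\mathbf 1_{Q_\zeta}(D)w_\xi^\sharp\|\le Ce^{-|\xi-\zeta|/2}\|J_\zeta e^{\psi_\xi}u\|\le Ce^{-|\xi-\zeta|/4}\|w_\zeta\| .
$$
Squaring and summing over $\zeta$ and $\xi$ proves (8). ∎

Put $R:=\log^2\tau$. Call $\xi$ *near* if $\operatorname{dist}(\xi,\Sigma)\le R$, and *far* otherwise. For each orthonormal pair, define
$$
q:=f-\Delta\psi+D\psi\cdot D\psi,\qquad
\Theta:=G+\sum_y\Big(|r^{[y]}-r|+|q^{[y]}|+R\,|\nabla\psi^{[y]}|\Big).
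$$
Property 3 and Bernstein's inequality give $|r^{[y]}-r|\le C\tau^{-0.95}\log^2\tau$. By properties 1 and 2,
$$
\lambda\le\Theta\le C\log^2\tau,\qquad[\Theta-G]_2\le C\tau^{-0.51}\log^3\tau .
$$
Set $\gamma:=1/100$. Then $[\Theta-G]_{2+\gamma}^{2+\gamma}\le\tau^{-1.02}(\log\tau)^C\le\lambda^{2+\gamma}$. Together with property 4, this gives
$$
[\Theta]_{2+\gamma}\le C\lambda . \tag{10}
$$

**Lemma 8.** *If $\xi$ is far, then*
$$
\|w_\xi\|\le\|h_\xi\|+CR^{-1}\|w_\xi^\sharp\| . \tag{11}
$$
*If $\xi$ is near, and $r,\Theta$ are taken at $\omega=\omega(\xi)$, then*
$$
\|(p(D)+r)w_\xi\|\le\|h_\xi\|+C\|\Theta w_\xi\|+\lambda\|w_\xi^\sharp\| . \tag{12}
$$

*Proof.* Drop the subscript $\xi$. For any function $v$,
$$
e^{\psi}\mathcal He^{-\psi}v=p(D)v-2(D+i\tau\mathbf e)\cdot(v\,D\psi)+(V-\Delta\psi+D\psi\cdot D\psi)v . \tag{13}
$$

Suppose first that $\xi$ is far. Take $v=e^\psi u$, apply $J_\xi$ and use (7). Then apply $(\tau^2+|D|^2)^{-1/2}$. The functions $V$, $\nabla\psi$ and $\Delta\psi$ are bounded on $\mathcal S$, so (5) gives
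$$
\|\operatorname{dist}(D,\Sigma)w\|\le\|h\|+C\|w\| .
$$
Since $R\le\operatorname{dist}(\eta,\Sigma)+|\eta-\xi|$ for every $\eta$, we obtain $R\|w\|\le\|h\|+C\|w^\sharp\|$. This proves (11).

Suppose now that $\xi$ is near. Then $\psi_\xi=\psi^\omega$ and $|\xi-\tau\omega|\le R$. Write $D+i\tau\mathbf e=(D-\tau\omega)+\tau(\omega+i\mathbf e)$. By Proposition 5, the right-hand side of (13) equals
$$
(p(D)+r+q)v-2(D-\tau\omega)\cdot(v\,D\psi).
$$
Using (7) and $\sum_y\theta_y=1$, we find
$$
(p(D)+r)w=h-\sum_y\theta_y(D)\Big((r^{[y]}-r+q^{[y]})w-2(D-\tau\omega)\cdot(w\,D\psi^{[y]})\Big).
$$
On the frequencies $|\eta-\xi|\le R$ we have $|\eta-\tau\omega|\le2R$. This part of $(p(D)+r)w$ thus has norm at most $\|h\|+C\|\Theta w\|$.

Multiplication by $r$ moves frequencies by less than one. The remaining part of $(p(D)+r)w$ therefore involves only the frequencies of $w$ with $|\eta-\xi|\ge R-1$. There, $|p(\eta)|+\|r\|_\infty\le C\tau|\eta-\xi|^2\le\lambda e^{|\eta-\xi|/2}/2$. So this part has norm at most $\lambda\|w^\sharp\|$. ∎

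## 5 Codimension bounds near the characteristic sphere

To use (12), we partition space into regions on which $r$ is almost constant. We then split the resulting operator into a part of small norm and a part of controlled Hilbert–Schmidt norm.

**Proposition 9.** *Let $K$ be a sufficiently large constant, let $\tau$ be large in terms of $K$, and let $\xi$ be near. There is a measurable function $m_\xi\ge0$ on $\mathcal B$ with*
$$
\operatorname{avg}_{\mathcal B}m_\xi\le C_KL^d\tau^{-2}\langle\operatorname{dist}(\xi,\Sigma)\rangle^{-3}\lambda^{-\gamma}\operatorname{avg}_x\Theta^{2+\gamma} \tag{14}
$$
*such that, for $u$ in a subspace of codimension at most $m_\xi(k)$,*
$$
\|w_\xi\|\le\lambda^{-1}\|h_\xi\|+CK^{-1}\|w_\xi^\sharp\| . \tag{15}
$$
*The constant in (15) does not depend on $K$.*

*Proof.* We again drop the subscript $\xi$.

*Step 1: freezing $r$.* Choose real smooth functions $\chi$ and $\kappa$, supported in $[-1,1]$ and $[1/2,2]$ respectively, with
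$$
\sum_{n\in\mathbb Z}\chi(t-n)^2=1\quad(t\in\mathbb R),\qquad\sum_{\varrho\ \rm dyadic}\kappa(t/\varrho)^2=1\quad(t>0).
$$
For $\iota=(\varrho,c)$ with $\varrho$ dyadic and $c\in\varrho\mathbb Z$, put
$$
\chi_\iota:=\kappa(G/\varrho)\,\chi\big((r-c)/\varrho\big).
$$
We keep only the finitely many indices for which $\chi_\iota\not\equiv0$; they satisfy $|c|\le C\log^2\tau$. We have $\sum_\iota\chi_\iota^2=1$, and the supports have bounded overlap. By property 4, on the support of $\chi_\iota$,
$$
|r-c|\le2G,\qquad|Z(D)\chi_\iota|\le CG,\qquad|\nabla^n\chi_\iota|\le C_n\tau^{-0.6}\quad(n\ge1). \tag{16}
$$
The Leibniz rule gives
$$
(p(D)+c)\chi_\iota w=\chi_\iota(p(D)+r)w+\big((c-r)\chi_\iota+Z(D)\chi_\iota-\Delta\chi_\iota\big)w+2D\chi_\iota\cdot(D-\tau\omega)w .
$$
Define $v_\iota:=(|p(D)+c|+\lambda)\chi_\iota w$ and $v:=(v_\iota)_\iota$, with $\|v\|^2=\sum_\iota\|v_\iota\|^2$. We have $\lambda\le G\le\Theta$ and $\tau^{-0.6}R\le\lambda$. Hence (12) and (16) yield
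$$
\|v\|\le C\big(\|h\|+\|\Theta w\|+\lambda\|w^\sharp\|\big). \tag{17}
$$
Put $N:=400(d+1)$. The last bound in (16) also gives
$$
\sum_\iota\|\langle D-\xi\rangle^N\chi_\iota w\|^2\le C\|w^\sharp\|^2 . \tag{18}
$$

*Step 2: splitting $\Theta w$.* For $j\ge0$, let
$$
E_j:=\{2^j\lambda\le\Theta<2^{j+1}\lambda\},\qquad\rho_j:=K4^{j/N}.
$$
Only those $j$ with $2^j\lambda\le C\log^2\tau$ occur. For each $j$ and $\iota$, divide frequency space into
$$
\begin{aligned}
\Omega^1_{j\iota}&:=\{|\eta-\xi|>\rho_j\},\\
\Omega^2_{j\iota}&:=\{|\eta-\xi|\le\rho_j,\ |p+c|>K2^j\lambda\},\\
\Omega^3_{j\iota}&:=\{|\eta-\xi|\le\rho_j,\ |p+c|\le K2^j\lambda\}.
\end{aligned}
$$
Then $\Theta w=I_1+I_2+I_3$, where
$$
I_l:=\sum_j\Theta\mathbf 1_{E_j}\sum_\iota\chi_\iota\,\mathbf 1_{\Omega^l_{j\iota}}(D)\,\chi_\iota w .
$$
The sets $E_j$ are disjoint, and $|\sum_\iota\chi_\iota z_\iota|^2\le\sum_\iota|z_\iota|^2$ for any numbers $z_\iota$. Therefore
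$$
\|I_l\|^2\le\sum_{j,\iota}4^{j+1}\lambda^2\,\|\mathbf 1_{\Omega^l_{j\iota}}(D)\chi_\iota w\|^2 .
$$
For $l=1$, use (18) and $\rho_j^{-2N}=K^{-2N}16^{-j}$. For $l=2$, note that the sum of $4^{j+1}\lambda^2$ over those $j$ with $K2^j\lambda<|p+c|$ is at most $CK^{-2}|p+c|^2$. We obtain
$$
\|I_1\|\le CK^{-1}\lambda\|w^\sharp\|,\qquad\|I_2\|\le CK^{-1}\|v\| . \tag{19}
$$

*Step 3: the Hilbert–Schmidt part.* We have $I_3=\mathcal Tv$, where
$$
\mathcal Tv:=\sum_{j,\iota}\Theta\mathbf 1_{E_j}\chi_\iota\,\frac{\mathbf 1_{\Omega^3_{j\iota}}(D)}{|p(D)+c|+\lambda}\,v_\iota .
$$
Compute the Hilbert–Schmidt norm in the basis of exponentials, whose frequencies lie in $k+(2\pi/L)\mathbb Z^d$. Averaging over $k$ turns the frequency sum into an integral:
$$
\operatorname{avg}_{\mathcal B}\|\mathcal T\|_{\rm HS}^2=\Big(\frac L{2\pi}\Big)^d\sum_{j,\iota}\operatorname{avg}_x\big(\Theta^2\mathbf 1_{E_j}\chi_\iota^2\big)\int_{\Omega^3_{j\iota}}\frac{d\eta}{(|p+c|+\lambda)^2}. \tag{20}
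$$

On $\Omega^3_{j\iota}$ we have $|p|\le\tau$, so (5) places this set within distance one of $\Sigma$. In particular it is empty unless $\langle\operatorname{dist}(\xi,\Sigma)\rangle\le C\rho_j$.

Now $\operatorname{Im}p=2\tau\,\eta\cdot\mathbf e$ and $\operatorname{Re}p=|\eta|^2-\tau^2$. On $\Omega^3_{j\iota}$, the condition $|p+c|\le t$ thus confines first $\eta\cdot\mathbf e$, and then $|\eta'|$, to intervals of length $Ct/\tau$. The angular variables contribute at most $C\rho_j^{d-2}$. So this part of $\Omega^3_{j\iota}$ has volume at most $C\rho_j^{d-2}t^2/\tau^2$.

Summing over $t=\lambda,2\lambda,4\lambda,\dots$ bounds the integral in (20) by
$$
C\tau^{-2}(j+\log K)\,\rho_j^{d+1}\langle\operatorname{dist}(\xi,\Sigma)\rangle^{-3}\le C_K\tau^{-2}\,2^{\gamma j}\langle\operatorname{dist}(\xi,\Sigma)\rangle^{-3}.
$$
Here we used $2(d+1)/N=\gamma/2$. Since $2^j\le\Theta/\lambda$ on $E_j$, the function $m_\xi:=K^2\|\mathcal T\|_{\rm HS}^2$ satisfies (14).

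*Step 4: absorption.* At most $m_\xi(k)$ singular values of $\mathcal T$ exceed $1/K$. Require $v$ to be orthogonal to the corresponding right singular vectors. These are linear conditions on $u$, and they give $\|I_3\|\le K^{-1}\|v\|$. By (19) and (17),
$$
\|\Theta w\|\le CK^{-1}\big(\|h\|+\|\Theta w\|+\lambda\|w^\sharp\|\big).
$$
For large $K$, the middle term is absorbed on the left. As $\Theta\ge\lambda$, inequality (15) follows. ∎

*Proof of Theorem 2.* Impose the conditions of Proposition 9 for all near $\xi\in\Xi$. Their number is at most $m(k):=\lfloor\sum_{\xi\text{ near}}m_\xi(k)\rfloor$. Square and sum (11) and (15), and use (8):
$$
\sum\|w_\xi\|^2\le2\lambda^{-2}\sum\|h_\xi\|^2+C(K^{-2}+R^{-2})\sum\|w_\xi\|^2 .
$$
Fix $K$, and then $\tau_0$, so large that the last term can be absorbed. By (9), we get $\|u\|\le C\lambda^{-1}e^{2\tau}\|\mathcal Hu\|$. This implies (4) for large $\tau$.

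It remains to choose $\mathbf e$ and $\xi_0$. Take them independent and uniform on the unit sphere and on $[0,1)^d$. Averaging over $\xi_0$ replaces the sum over $\Xi$ by an integral over the $R$-neighbourhood of $\Sigma$.

In the coordinates $(\xi\cdot\mathbf e,|\xi'|,\omega)$, the volume element there is at most $C\tau^{d-2}$ times the product measure. The weight $\langle\operatorname{dist}(\xi,\Sigma)\rangle^{-3}$ is integrable in the first two coordinates. Thus (14) and (10) give
$$
\operatorname{avg}_{\mathbf e,\xi_0}\operatorname{avg}_{\mathcal B}m\le CL^d\tau^{d-4}\lambda^{-\gamma}[\Theta]_{2+\gamma}^{2+\gamma}\le CL^d\tau^{d-4}\lambda^2=CL^d\tau^{d-5}\delta(\tau).
$$
At least one choice of $(\mathbf e,\xi_0)$ satisfies this bound. ∎

## 6 Related work

Table 1 lists bounds that require nothing of the law of the potential beyond stationarity.

**Table 1.** Bounds on $\nu([E-\varepsilon,E+\varepsilon])$ up to constants, with $\ell=\log(1/\varepsilon)$.

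| Dimension | Potential | Bound | Source |
|---|---|---|---|
| $1$ | bounded | $\ell^{-1}$ | Craig and Simon (1983a) |
| $2$ | bounded | $\ell^{-1/4}$ | Bourgain and Klein (2013) |
| $3$ | bounded | $\ell^{-1/8}$ | Bourgain and Klein (2013) |
| $4$ | analytic | $\ell^{-1/6}$ | Theorem 1 |
| $5$ | analytic | $(\log\ell)^{-1/2}$ | Theorem 1 |

**Lattice operators.** On $\mathbb Z^d$, Craig and Simon (1983b) proved log-Hölder continuity in every dimension using subharmonicity. Delyon and Souillard (1984) gave a short proof of continuity. It rests on the fact that a solution in a box is determined by its values at finitely many sites near the boundary, which has no direct counterpart in the continuum. On covering manifolds the density of states can have atoms; see Lenz, Peyerimhoff, Post and Veselić (2008).

**Bounds from unique continuation.** The closest earlier work is that of Bourgain and Klein (2013), extended to singular potentials by Klein and Tsang (2016). Given a positive density of states in a narrow energy window, they construct an approximate solution in a box of side $R$ that nearly vanishes to order about $R^{d/(d-1)}$. Quantitative unique continuation, as in Bourgain and Kenig (2005), limits this order to about $R^{4/3}$. The comparison succeeds when $d<4$. Meshkov (1992) showed that the exponent $4/3$ is optimal for complex bounded potentials. Our proof estimates the number of exceptional solutions and does not use unique continuation.

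**Bounds from randomness.** For alloy-type models with continuously distributed couplings, Wegner estimates give continuity in every dimension (Combes, Hislop and Klopp, 2007). For independent couplings with singular laws, Germinet and Klein (2013) obtain log-Hölder continuity in the region of localisation. Both arguments depend on the law of the couplings.

**Complex quasimomenta and weights.** Complex quasimomenta were introduced by Thomas (1973) to exclude eigenvalues of periodic operators. His argument requires $\tau$ to grow with the period, whereas Theorem 2 trades invertibility for a bound that is uniform in the period.

Removing a lower-order term by solving a Cauchy–Riemann equation along planes is a device of Nakamura and Uhlmann (1994). It was used for periodic magnetic operators by Sobolev (1999) and by Kuchment and Levendorskiĭ (2002). The conjugating operators in those works are bounded uniformly in $\tau$. Ours can be exponentially large, which is why analyticity is needed. Exponential weights on phase space are standard in analytic microlocal analysis (Sjöstrand, 1982; Martinez, 2002), and Lemma 6 is a frequency-space form of the conjugation of Combes and Thomas (1973).

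The gain from averaging over the direction of a complex frequency is due to Haberman and Tataru (2013), in their work on Calderón's problem. The splitting by level sets in Proposition 9 follows Cwikel (1977).

## Appendix A. Proofs of the reduction and the decomposition

### A.1 Reduction to normalised potentials

*Proof of Lemma 4.* The Feynman–Kac formula reads
$$
e^{-tH}(x,x)=(4\pi t)^{-d/2}\,\mathbf E\exp\Big(-\int_0^tV(x+\mathbf b_s)\,ds\Big),
$$
where $\mathbf b$ is the Brownian bridge from $0$ to $0$ associated with $\Delta$. It bounds $\nu((-\infty,E_0+1])$ in terms of $M$ and $E_0$, so only small $\varepsilon$ need be considered.

*Periodisation.* For a positive integer $L$, let $\phi_L$ be the convolution of $\mathbf 1_{[0,L)^d}$ with $\pi^{-d/2}e^{-|x|^2}$, and put
$$
V^L(z):=\sum_{n\in\mathbb Z^d}\phi_L(z-Ln)V(z-Ln).
$$
The translates of $\phi_L$ sum to one, and $\sum_n|\phi_L(z-Ln)|\le e^{|\operatorname{Im}z|^2}$. Thus $V^L$ is periodic and lies in $\mathcal A(a,Me^{a^2})$. On $\mathbb R^d$ it satisfies $|V^L|\le M$ and $|V^L-V|\le2M(1-\phi_L)$.

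For each fixed $b\in\mathbb R^d$, the average of $1-\phi_L(x+b)$ over $x\in[0,L)^d$ tends to zero as $L\to\infty$. Let $\nu_L$ be the density of states of $V^L$. The Feynman–Kac formula, stationarity and dominated convergence show that the Laplace transform of $\mathbb E\nu_L$ tends to that of $\nu$ at every $t>0$. All these measures are supported in $[-M,\infty)$, so they converge vaguely. Hence
$$
\nu([E-\varepsilon,E+\varepsilon])\le\liminf_{L\to\infty}\mathbb E\,\nu_L([E-2\varepsilon,E+2\varepsilon]).
$$
It is therefore enough to treat periodic potentials in a fixed class $\mathcal A(a,M)$, uniformly in the period.

*Dilation.* For such a potential, Cauchy's estimates give $\|\Delta^nV\|_\infty\le M(4dn^2/a^2)^n$. On the Fourier support of $V_\alpha$, the symbol $|\eta|^{-2}$ agrees with one whose kernel has $L^1$ norm at most $C\alpha^{-2}$. Hence $\|V_\alpha\|_\infty\le C(Cn/\alpha)^{2n}$ for all $n\ge0$. Taking $n=\lfloor c_1\alpha\rfloor$ with $c_1$ small gives $\|V_\alpha\|_\infty\le Ce^{-c_1\alpha}$.

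Let $\sigma\le1$ be dyadic and small in terms of $a$ and $d$. Then $\tilde V(x):=\sigma^2(V(\sigma x)-E)$ is normalised, with $B$ depending only on $a$, $M$ and $E_0$. Its density of states satisfies $\tilde\nu([-\sigma^2\varepsilon,\sigma^2\varepsilon])=\sigma^d\nu([E-\varepsilon,E+\varepsilon])$. ∎

### A.2 Construction of the weights

*Proof of Proposition 5.* We use the standard bounds for a periodic function with Fourier support in $\{|\eta|\le4\alpha\}$. A derivative multiplies its $L^2$ or $L^\infty$ norm by at most $4\alpha$. Translation by $iy$ multiplies these norms by at most $e^{4\alpha|y|}$.

*Step 1: averaging over planes.* Put $\Pi_\beta^\omega:=\varphi(|D_\parallel|/\beta)$. These operators are uniformly bounded on $L^\infty$. For fixed $\eta\ne0$, the proportion of orthonormal pairs with $|\eta_\parallel|\le s|\eta|$ is at most $Cs^2$. By Parseval's identity,
$$
[\Pi^\omega_{s\alpha}V_\alpha]_2\le Cs\,\mu_\alpha^{1/2}\qquad(s>0). \tag{21}
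$$

*Step 2: the decomposition.* Let $s_0$ be the largest dyadic number not exceeding $\tau^{-0.51}$. The indices $\alpha$ and $s$ will be dyadic, with
$$
A:=\tau^2\alpha>1,\qquad s_0<s\le2 .
$$
In particular $s>\tau^{-0.51}$. For each such pair, define
$$
T^\omega:=(\Pi^\omega_{s\alpha}-\Pi^\omega_{s\alpha/2})S_{2\alpha},\qquad U^\omega:=\Pi^\omega_{4s\alpha}V_\alpha,\qquad t:=c_0A^{0.99}s^{2.01}.
$$
The small constant $c_0$ is fixed in Step 4.

On the Fourier support of $V_\alpha$ we have $|\eta|\le2\alpha$. Replacing $\omega$ by $\omega'$ with $|\omega-\omega'|\le s$ therefore changes $|\eta_\parallel|$ by at most $2s\alpha$. It follows that
$$
T^\omega U^{\omega'}=(\Pi^\omega_{s\alpha}-\Pi^\omega_{s\alpha/2})V_\alpha\qquad\text{whenever }|\omega-\omega'|\le s. \tag{22}
$$
Averaging over the cap of unit vectors $\omega'\perp\mathbf e$ with $|\omega-\omega'|\le s$, put
$$
g^\omega:=\operatorname{avg}_{\omega'}\big(U^{\omega'}\mathbf 1_{\{|U^{\omega'}|\le t\}}\big),\qquad b^\omega:=\operatorname{avg}_{\omega'}\big(U^{\omega'}\mathbf 1_{\{|U^{\omega'}|>t\}}\big).
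$$
Finally, let $r_0:=S_{\tau^{-2}}V$ and
$$
\psi:=\sum_{\alpha,s}Z(D)^{-1}T^\omega g^\omega,\qquad r:=r_0+\sum_{\alpha,s}T^\omega b^\omega,\qquad f:=\sum_{\alpha>\tau^{-2}}\Pi^\omega_{s_0\alpha}V_\alpha .
$$
The inverse is well defined because $|Z(\eta)|=2\tau|\eta_\parallel|\ge\tau s\alpha$ on the support of the symbol of $T^\omega$. By (1), the series converge on a neighbourhood of $\mathcal S$. Since $\Pi^\omega_{2\alpha}V_\alpha=V_\alpha$, summing (22) gives $V=Z(D)\psi+r+f$.

*Step 3: kernel bounds.* For $\beta>0$, put
$$
W_{\beta,\alpha}(x):=\beta^2\alpha^{d-2}\big(1+\beta^2|x_\parallel|^2+\alpha^2|x_\perp|^2\big)^{-d}.
$$
Its integral does not depend on $\alpha$ or $\beta$. For $\beta\le2\alpha$,
$$
|\nabla_\parallel W_{\beta,\alpha}|\le C\beta W_{\beta,\alpha},\qquad|\nabla^nW_{\beta,\alpha}|\le C_n\alpha^nW_{\beta,\alpha}. \tag{23}
$$

Write $T$ for the symbol of $T^\omega$, and $\partial_\omega$ for the derivative along a unit-speed curve of directions orthogonal to $\mathbf e$. Consider the symbols
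$$
T,\qquad\frac{\eta_\parallel}{s\alpha}T,\qquad\Big(\frac\eta\alpha\Big)^{\otimes n}T,\qquad\tau s\alpha\,\frac TZ,\qquad\tau s^2\alpha\,\partial_\omega\frac TZ . \tag{24}
$$
In the variables $(\eta_\parallel/s\alpha,\eta_\perp/\alpha)$, each is supported in a fixed ball and has bounded derivatives of every order. For the last one, note that $T/Z$ depends on $\omega$ only through $\eta\cdot\omega/s\alpha$, whose derivative is $s^{-1}\dot\omega\cdot\eta_\perp/\alpha$. The kernels of these symbols are therefore bounded by constant multiples of $W_{s\alpha,\alpha}$.

*Step 4: property 1.* We claim that $e^{4d\alpha}\|g^\omega\|_\infty\le Ct$, with $C$ independent of $c_0$. For $\alpha\le1$, this follows from the truncation. For $\alpha>1$, it follows from (1), since then $t\ge c_0\tau^{0.95}\ge1$ for large $\tau$.

The same bound holds for each of the functions averaged in $g^\omega$. The normalised indicators of the caps about $\omega_1$ and $\omega_2$ differ by at most $C|\omega_1-\omega_2|/s$ in $L^1$. Thus
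$$
e^{4d\alpha}\|g^{\omega_1}-g^{\omega_2}\|_\infty\le Ct\,|\omega_1-\omega_2|/s .
$$
Now use the last two symbols in (24). On $\mathcal S$, both the size of the $(\alpha,s)$ term of $\psi$ and its Lipschitz constant in $\omega$ are at most
$$
\frac{Ct}{\tau s^2\alpha}=Cc_0\,\tau A^{-0.01}s^{0.01}.
$$
The sum over $\alpha$ and $s$ is at most $Cc_0\tau$. Fix $c_0$ so that this is at most $\tau/100$.

We also have $\|g^\omega\|_\infty\le Ce^{-5d\alpha}$. The first and second derivatives of the $(\alpha,s)$ term are thus at most $Ce^{-\alpha}/(\tau s)$ on $\mathcal S$. Their sum is at most $C\tau^{-0.49}\log\tau\le1$.

*Step 5: property 2.* Averaging over caps is a contraction for each norm $[\,\cdot\,]_q$ with $q\ge1$. So (21) and (1) give $[g^\omega]_2\le Cse^{-5d\alpha}$. The $(\alpha,s)$ term therefore contributes at most $Ce^{-\alpha}/\tau$ to $[\,|\nabla\psi^{[y]}|+|\Delta\psi^{[y]}|\,]_2$. The total is at most $C\tau^{-1}\log^2\tau$.

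The $\alpha$ term of $f$ is at most $Ce^{-\alpha}$ on $\mathcal S$. By (21), it contributes at most $Cs_0e^{-\alpha}$ to $[f^{[y]}]_2$. Since $\sum_{\alpha>\tau^{-2}}e^{-\alpha}\le C\log\tau$, property 2 follows.

*Step 6: property 3.* We have $|U^\omega|\le C_2$ for a constant $C_2$, so $b^\omega$ vanishes unless $t<C_2$. Call the pairs $(\alpha,s)$ with $t<C_2$ *active*. Since $0.99/2.01>0.49$ and $s>\tau^{-0.51}$, active pairs satisfy
$$
s\le CA^{-0.49},\qquad A\le C\tau^{1.05},\qquad\alpha\le C\tau^{-0.95}. \tag{25}
$$
There are $O(\log^2\tau)$ of them. Each $T^\omega b^\omega$ is bounded by a constant. It is also real, because $b^\omega$ is real and $T$ is real and even. This proves property 3.

*Step 7: the pointwise bounds in property 4.* For an active pair, put $\beta:=s\alpha A^{-0.1}$, so that $W_{s\alpha,\alpha}\le A^{0.2}W_{\beta,\alpha}$. Define
$$
Y_{\alpha,s}:=\tau^{-1}A^{1.2}s\;W_{\beta,\alpha}*|b^\omega|,\qquad Y_0:=\tau\,W_{\tau^{-2},\tau^{-2}}*|\nabla r_0|,
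$$
$$
G^2:=\lambda^2+Y_0+\sum_{\rm active}Y_{\alpha,s}.
$$
We have $Y_0\le C/\tau$. By (25), the sum is at most $C\tau^{-1}(\tau^{1.05})^{0.71}$. Hence $G\le C\tau^{-1/8}\le1$.

Note that $\tau s\alpha=\tau^{-1}As$. The second and third symbols in (24) give
$$
\tau|\nabla_\parallel T^\omega b^\omega|\le CY_{\alpha,s},\qquad|\nabla^nT^\omega b^\omega|\le\frac{C_n}{\tau s}Y_{\alpha,s}\le C_n\tau^{-0.49}Y_{\alpha,s}.
$$
Since $\nabla r_0=S_{2\tau^{-2}}\nabla r_0$, we also have $\tau|\nabla^nr_0|\le C_nY_0$. Consequently,
$$
\tau|\nabla_\parallel r|\le CG^2,\qquad|\nabla^nr|\le C_n\tau^{-0.49}G^2\le C_n\tau^{-0.6}G .
$$

For the derivatives of $G$, observe that (25) gives
$$
\tau\beta=\tau^{-1}A^{0.9}s\le C\tau^{-1}A^{0.41}\le C\tau^{-0.56}\le\lambda .
$$
By (23), we get $\tau|\nabla_\parallel G^2|\le C\lambda G^2$ and $|\nabla^nG^2|\le C_n\tau^{-0.95}G^2$. The chain rule gives the stated bounds for $G$.

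*Step 8: the moment bound in property 4.* On the set where $|U^\omega|>t$ we have $|U^\omega|^{5/4}\le t^{-3/4}|U^\omega|^2$. By (21),
$$
[b^\omega]_{5/4}\le Ct^{-3/5}s^{8/5}\mu_\alpha^{4/5}\le CA^{-0.594}s^{0.394}\mu_\alpha^{1/2}.
$$
Young's inequality gives $[Y_{\alpha,s}]_{5/4}\le C\tau^{-1}A^{0.606}s^{1.394}\mu_\alpha^{1/2}$. We have $0.49\times1.394>0.68$. Summing over $s\le CA^{-0.49}$ thus yields
$$
\sum_s[Y_{\alpha,s}]_{5/4}\le C\tau^{-1}A^{-1/20}\mu_\alpha^{1/2}.
$$
For the lowest frequencies,
$$
[Y_0]_{5/4}\le C\tau[\nabla r_0]_2\le C\tau^{-1}\sum_{\alpha\le\tau^{-2}}\tau^2\alpha\,\mu_\alpha^{1/2}.
$$
Adding these bounds gives $[G^2]_{5/4}\le\lambda^2+C\delta(\tau)/\tau\le C\lambda^2$, that is, $[G]_{5/2}\le C\lambda$. ∎
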